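# Time-uniform solution and sharp error bounds for perturbation theory in a general quantum system

Claude

*Autonomous unpublished manuscript*

**Abstract.** By summing resolvent estimates over all gaps of the unperturbed spectrum at once, we obtain an expansion of the time evolution operator without secular terms, with explicit error bounds that hold for all times and in any dimension. The expansion converges whenever the norm $v$ of the perturbation is less than half the gap $d$, and this range is optimal. For nondegenerate levels it is the all-order form of the improved perturbation scheme conjectured by A. M. Wang. For degenerate levels and continuous bands it raises the known convergence threshold from $d/4\pi$ to $d/2$. We then prove a nonlinear inequality for spectral projections. It shows that, for $v<d/2$, the transition probability between two energy sets at distance $d$ never exceeds $\sin^2(\pi v/d)$, and that an isolated spectral subspace turns by at most $\pi v/2d$. The second bound settles the subspace perturbation problem of Kostrykin, Makarov and Motovilov. A solvable example attains both bounds.

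## I. INTRODUCTION

A closed quantum system evolves by the operator $e^{-iHt}$ ($\hbar=1$), which can rarely be written in closed form. One therefore puts $H=H_0+H_1$, where the eigenvalue problem $H_0|\Phi^\gamma\rangle=E_\gamma|\Phi^\gamma\rangle$ is solved. Wang [1] found the general term of the expansion $e^{-iHt}=\sum_l A_l(t)$ in powers of $H_1$:

$$
A_l^{\gamma\gamma'}(t)=\sum_{\gamma_1,\dots,\gamma_{l+1}}\left[\sum_{i=1}^{l+1}\frac{e^{-iE_{\gamma_i}t}}{\prod_{j\ne i}(E_{\gamma_i}-E_{\gamma_j})}\right]\prod_{j=1}^{l}H_1^{\gamma_j\gamma_{j+1}}\;\delta_{\gamma\gamma_1}\delta_{\gamma_{l+1}\gamma'} . \tag{1}
$$

Coinciding energies are understood as limits. These limits produce secular terms $t^me^{-iE_\gamma t}$, which spoil any truncation at long times. Wang found in low orders that the secular terms can be absorbed into shifted energies, and he conjectured that the pattern continues. He gave no error estimate for the resulting improved solution.

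Secular terms have since been removed to all orders at the formal level [2], and time-uniform bounds have been proved for sufficiently weak perturbations [3–5]. The most general of these, due to Szabó et al. [5], requires $v<d/4\pi$, where $v=\|H_1\|$ and $d$ is the smallest gap. The gaps, however, cannot close before $v=d/2$. Even the static question, whether spectral subspaces turn by less than a right angle for all $v<d/2$, has been open since Ref. [6]. To our knowledge the best result covers $v<0.4548\ldots d$ [7].

In this paper we treat the whole range $v<d/2$ and obtain three results.

1. The improved solution converges in norm, uniformly in time. For nondegenerate levels its $n$th term has norm at most $3.5\,n^{-1/2}(2v/d)^n$, which is optimal up to the numerical factor. A corresponding expansion holds for degenerate levels and bands of any width.
2. The transition probability between energy sets at distance $d$ is at most $\sin^2(\pi v/d)$ at all times.
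3. A spectral subspace isolated by the distance $d$ turns by at most $\pi v/2d$.

The last two bounds are attained for every $v<d/2$.

The paper has three parts. Sections II–IV derive the solution, and Sec. V compares it with earlier theories. Section VI states an angle inequality, which is applied to the transition probability in Sec. VII and to the perturbed state in Sec. VIII. Section IX establishes optimality by two examples, and Sec. X concludes. Two proofs are placed in the appendices.

## II. EXPANSION FORMULA OF THE SPECTRAL PROJECTIONS

Throughout, $H_0$ is self-adjoint and possibly unbounded, $H_1$ is bounded and self-adjoint, and $H(\lambda)=H_0+\lambda H_1$.

In Secs. II–IV we assume that the spectrum of $H_0$ lies in closed intervals $I_\gamma$, labelled in increasing order, with neighbours at distance at least $d$. There may be infinitely many intervals, and points and half-lines are allowed. We also assume

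$$
0<\varepsilon\equiv 2v/d<1 .
$$

Let $c_\gamma$ be the midpoint of the gap between $I_\gamma$ and $I_{\gamma+1}$. For real $|\lambda|<1/\varepsilon$, no $c_\gamma$ lies in the spectrum of $H(\lambda)$. Let $\Pi_\gamma(\lambda)$ be the spectral projection of $H(\lambda)$ for energies below $c_\gamma$, and put $P_\gamma(\lambda)=\Pi_\gamma(\lambda)-\Pi_{\gamma-1}(\lambda)$. At an end of the spectrum the missing $\Pi$ is $0$ or $1$. We write $P_\gamma=P_\gamma(0)$.

Put $R_\gamma(s)=(c_\gamma+is-H_0)^{-1}$, so that $\|R_\gamma(s)\|\le(d^2/4+s^2)^{-1/2}$. The principal value of $\int ds\,(c+is-E)^{-1}$ is $\pi\,\mathrm{sgn}(c-E)$. The Neumann series for the resolvent therefore gives $\Pi_\gamma(\lambda)=\sum_n\lambda^n\Pi^{(n)}_\gamma$, with

$$
\Pi_\gamma^{(n)}=\frac1{2\pi}\int_{-\infty}^{\infty}R_\gamma(s)\,[H_1R_\gamma(s)]^n\,ds\qquad(n\ge1). \tag{2}
$$

Since $\|\Pi^{(n)}_\gamma\|\le\varepsilon^n/2$, this defines $P_\gamma(\lambda)=\sum_n\lambda^nP_\gamma^{(n)}$ for complex $|\lambda|<1/\varepsilon$. By analyticity, $P_\gamma(\lambda)$ remains an idempotent commuting with $H(\lambda)$, and $P_\gamma(\lambda)^\dagger=P_\gamma(\bar\lambda)$.

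Bounds on single levels cannot simply be added over $\gamma$. What we need is the following estimate. *For all unit vectors $x,y$,*

$$
\sum_\gamma\big|\langle x|P_\gamma^{(n)}|y\rangle\big|\le\kappa_n\varepsilon^n, \tag{3}
$$

*where*

$$
\kappa_0=1,\qquad\kappa_1=\frac\pi2,\qquad\kappa_n=\frac\pi2\int_0^{\pi/2}\cos^{n-2}\alpha\,d\alpha\quad(n\ge2). \tag{4}
$$

We have $\kappa_2=\pi^2/4$. For $n\ge3$, the inequality $\cos\alpha\le e^{-\alpha^2/2}$ gives $\kappa_n\le(\pi/2)^{3/2}(n-2)^{-1/2}$. Hence $\kappa_n\le3.5/\sqrt n$ for all $n\ge1$.

The case $n=0$ of Eq. (3) is the Schwarz inequality. Next let $n\ge2$. Seen from a point of the spectrum of $H_0$, the successive midpoints on either side are at distances at least $d/2,3d/2,\dots$. The spectral theorem gives

$$
\sum_\gamma\|R_\gamma(s)y\|^2\le\sum_{k\in\mathbb Z}\frac1{(k+\frac12)^2d^2+s^2}=\frac{\pi}{sd}\tanh\frac{\pi s}{d}, \tag{5}
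$$

and the same bound holds for $R_\gamma(s)^\dagger x$. In Eq. (2) we estimate the $n-1$ inner resolvents by their norms, and the two outer ones by Eq. (5) and the Schwarz inequality. Each $\Pi_\gamma$ occurs in two of the $P_\gamma$. With $s=ud/2$ we obtain

$$
\sum_\gamma\big|\langle x|P_\gamma^{(n)}|y\rangle\big|\le\varepsilon^n\int_0^\infty(1+u^2)^{-(n-1)/2}\,\frac{\tanh(\pi u/2)}{u}\,du .
$$

For real $w\neq0$ we have $\sinh^{-2}w=\sum_k(w+ik\pi)^{-2}\ge w^{-2}-1/3$, and so $\coth^2w\ge w^{-2}+4/\pi^2$. This means $\tanh(\pi u/2)/u\le(\pi/2)(1+u^2)^{-1/2}$. The substitution $u=\tan\alpha$ now gives Eq. (3).

For $n=1$, take finitely many phases $z_\gamma$ and put $Z=\sum z_\gamma P_\gamma$ and $Z^{(1)}=\sum z_\gamma P_\gamma^{(1)}$. The first-order part of $[H(\lambda),P_\gamma(\lambda)]=0$ gives

$$
[H_0,Z^{(1)}]=[Z,H_1]\equiv C,\qquad\|C\|\le2v .
$$

The diagonal blocks $P_\beta CP_\beta$ vanish. So do those of $Z^{(1)}$, by the first-order part of $P_\gamma(\lambda)^2=P_\gamma(\lambda)$.

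We use the standard solution of the Sylvester equation [8,9]. If $g$ is integrable and $\int g(t)e^{i\omega t}dt=1/\omega$ for $|\omega|\ge d$, then block by block

$$
Z^{(1)}=\int g(t)\,e^{iH_0t}Ce^{-iH_0t}\,dt .
$$

By a theorem of Sz.-Nagy, the infimum of $\int|g|$ over such $g$ is $\pi/2d$ [9]. Thus $\|Z^{(1)}\|\le\pi\varepsilon/2$. Choosing the phases to make every $z_\gamma\langle x|P_\gamma^{(1)}|y\rangle$ nonnegative completes the proof of Eq. (3).

It follows that for arbitrary numbers $|z_\gamma|\le1$ the sum below converges weakly, and

$$
\Big\|\sum_\gamma z_\gamma P_\gamma^{(n)}\Big\|\le\kappa_n\varepsilon^n . \tag{6}
$$

## III. EXPRESSION OF THE TIME EVOLUTION OPERATOR

In this section each $I_\gamma$ is a nondegenerate level $E_\gamma$, as in Wang's scheme. Then $P_\gamma(\lambda)$ has rank one. Its eigenvalue $E_\gamma(\lambda)$ is analytic for $|\lambda|<1/\varepsilon$ and stays within $|\lambda|v<d/2$ of $E_\gamma$ [10]. Cauchy's estimate gives

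$$
E_\gamma(\lambda)=E_\gamma+\sum_{a\ge1}\lambda^aG_\gamma^{(a)},\qquad|G_\gamma^{(a)}|\le\frac d2\,\varepsilon^a . \tag{7}
$$

The $G_\gamma^{(a)}$ are the Rayleigh–Schrödinger corrections. When $H_1$ has zero diagonal, they are the revision energies of Ref. [1].

For real $\lambda$ we have $e^{-iH(\lambda)t}=\sum_\gamma e^{-iE_\gamma(\lambda)t}P_\gamma(\lambda)$. At fixed $t$ the exponentials are bounded by $e^{d|t|/2}$ on the complex disc. By Eq. (3) we may therefore expand the matrix elements term by term in $\lambda$, which yields

$$
A_l(t)=\sum_\gamma e^{-iE_\gamma t}\sum_{m=0}^{l}\frac{(-it)^m}{m!}\sum_{\substack{a_1+\dots+a_m+n=l\\ a_i\ge1,\ n\ge0}}G_\gamma^{(a_1)}\cdots G_\gamma^{(a_m)}\,P_\gamma^{(n)} . \tag{8}
$$

The part of Eq. (1) free of powers of $t$ is thus $\sum_\gamma e^{-iE_\gamma t}P_\gamma^{(l)}$. All the secular terms arise from these parts by the replacement $E_\gamma\to\widetilde E_\gamma\equiv E_\gamma(1)$. This is Wang's conjecture, to every order.

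Equation (3) also permits us to exchange the sums over $\gamma$ and $n$, so that

$$
e^{-iHt}=\sum_{n=0}^\infty\ \sum_\gamma e^{-i\widetilde E_\gamma t}P_\gamma^{(n)} . \tag{9}
$$

Time now enters only through phases, and Eq. (6) applies. *For every $N\ge0$,*

$$
\sup_{t}\Big\|e^{-iHt}-\sum_{n=0}^N\sum_\gamma e^{-i\widetilde E_\gamma t}P_\gamma^{(n)}\Big\|\le\sum_{n>N}\kappa_n\varepsilon^n\le\frac{3.5\,\varepsilon^{N+1}}{(1-\varepsilon)\sqrt{N+1}} . \tag{10}
$$

In practice the energies are known only to some order $L$. Changing the phases in $\sum_\gamma e^{-i\widetilde E_\gamma t}P_\gamma(1)$ costs the largest single phase error, because these projections are orthogonal. We may then truncate the projections as before. By Eq. (7) the total error is at most

$$
\frac1{1-\varepsilon}\left[\frac{3.5\,\varepsilon^{N+1}}{\sqrt{N+1}}+\frac{d|t|}{2}\,\varepsilon^{L+1}\right]. \tag{11}
$$

Thus $N$ sets the accuracy, and the time over which it holds grows exponentially with $L$.

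## IV. SOLUTION FOR DEGENERATE LEVELS AND BANDS

We return to general intervals $I_\gamma$, where the shifted energies must be replaced by an effective Hamiltonian. Fix $\gamma$ and write $P=P_\gamma$, $Q=1-P$ and $\mathcal P=P_\gamma(\lambda)$. For complex $\lambda$ with $\rho=|\lambda|\varepsilon<1$, let $r\in[0,1)$ be the root of $\rho(1+r^2)=2r$.

In Appendix B we prove that $M=P\mathcal PP$ is invertible on the range of $P$. We also prove that $X=Q\mathcal PPM^{-1}$ and $Y=M^{-1}P\mathcal PQ$ satisfy

$$
\begin{gathered}
\mathcal P=(P+X)M(P+Y),\qquad M^{-1}=P+YX,\\
\|X\|,\|Y\|\le r,\qquad\|[H_0,X]\|,\ \|[H_0,Y]\|\le rd .
\end{gathered} \tag{12}
$$

Define $S_\gamma=(P+YX)^{1/2}=M^{-1/2}$ on the range of $P$ by the binomial series, and put

$$
W_\gamma=\mathcal PPS_\gamma,\qquad D_\gamma=S_\gamma^{-1}[H_0,S_\gamma]+\lambda S_\gamma^{-1}(P+Y)H_1S_\gamma . \tag{13}
$$

For real $\lambda$, Eq. (12) gives $W_\gamma^\dagger W_\gamma=P$ and $W_\gamma W_\gamma^\dagger=\mathcal P$. Hence $W=\sum_\gamma W_\gamma$ is unitary. It is the transformation of des Cloizeaux [11].

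Since $\mathcal P$ commutes with $H(\lambda)$ and $P\mathcal P=M(P+Y)$, we find

$$
W_\gamma^\dagger H(\lambda)W_\gamma=S_\gamma M(P+Y)H(\lambda)S_\gamma=H_0P+D_\gamma .
$$

With the block-diagonal Hermitian operator $D=\bigoplus_\gamma D_\gamma$, we obtain at $\lambda=1$

$$
e^{-iHt}=W\,e^{-i(H_0+D)t}\,W^\dagger . \tag{14}
$$

*Both $W$ and $D$ are norm-analytic for $|\lambda|<1/\varepsilon$. They have $W^{(0)}=1$ and $D^{(0)}=0$, and for $n\ge1$ their Taylor coefficients obey*

$$
\|W^{(n)}\|\le10\sqrt n\,\varepsilon^n,\qquad\|D^{(n)}\|\le3d\sqrt n\,\varepsilon^n . \tag{15}
$$

To prove the first bound, write $W=TS$ with $T=\sum_\gamma P_\gamma(\lambda)P_\gamma$ and $S=\bigoplus_\gamma S_\gamma$. Any finite part of $T^{(n)}=\sum_\gamma P_\gamma^{(n)}P_\gamma$ is the average of $(\sum z_\gamma P_\gamma^{(n)})(\sum z_\beta P_\beta)$ over independent signs $z_\gamma=\pm1$. Hence $\|T^{(n)}\|\le\kappa_n\varepsilon^n$ by Eq. (6).

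Von Neumann's inequality states that $\|f(K)\|\le\sup_{|z|\le1}|f(z)|$ for a contraction $K$ and $f$ analytic on the closed disc. It gives

$$
\|S_\gamma\|\le(1+r^2)^{1/2},\qquad\|S_\gamma^{-1}\|\le(1-r^2)^{-1/2}.
$$

Cauchy's estimate then yields $\|S^{(n)}\|\le\sqrt2\,\varepsilon^n$. Therefore

$$
\|W^{(n)}\|\le\sqrt2\,\varepsilon^n\sum_{m=0}^n\kappa_m\le7\sqrt{2n}\,\varepsilon^n\le10\sqrt n\,\varepsilon^n .
$$

For the second bound, Eq. (12) gives $\|[H_0,YX]\|\le2r^2d$. The Leibniz rule, applied to the binomial series, gives $\|[H_0,S_\gamma]\|\le r^2d\,(1-r^2)^{-1/2}$. Using $\|P+Y\|\le(1+r^2)^{1/2}$ and $|\lambda|v(1+r^2)=rd$, we get

$$
\|D_\gamma\|\le\frac{r^2d}{1-r^2}+\frac{rd}{\sqrt{1-r^2}}\le d\,\frac{1+r^2}{1-r^2}=\frac{d}{\sqrt{1-\rho^2}} .
$$

Cauchy's estimate on the circle $\rho^2=n/(n+1)$ gives $\|D^{(n)}\|\le d\sqrt{e(n+1)}\,\varepsilon^n$. This proves Eq. (15).

Let $W_{[N]}$ and $D_{[L]}$ be the partial sums of orders $N$ and $L$ at $\lambda=1$, and put

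$$
\eta_N=\sum_{n>N}\sqrt n\,\varepsilon^n\le\frac{\sqrt{N+1}\,\varepsilon^{N+1}}{(1-\varepsilon)^{2}} .
$$

The operator $D_{[L]}$ is Hermitian. Equations (14) and (15), with Duhamel's formula, give

$$
\big\|e^{-iHt}-W_{[N]}\,e^{-i(H_0+D_{[L]})t}\,W_{[N]}^\dagger\big\|\le10\eta_N(2+10\eta_N)+3d|t|\,\eta_L . \tag{16}
$$

For $L=\infty$ the bound is independent of time. It never involves the number of bands, their widths or their degeneracies.

## V. COMPARING WITH EARLIER PERTURBATION THEORIES

### A. Comparing with the time-dependent theories

Equation (1) is the divided-difference form of the Dyson series, which was later extended to time-dependent perturbations [12]. The algebra in Eq. (8) is a consequence of Kato's analytic perturbation theory [10], and an all-order removal of secular terms appears in Ref. [2]. Our contribution is the control of the rearranged series by Eqs. (3), (10) and (11).

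The closest estimate is that of Motovilov and Shkalikov [13]. They proved that the subspaces belonging to the $P_\gamma(\lambda)$ form an unconditional basis when $|\lambda|v<d/2$. The idea of summing resolvents over the midpoints of the gaps comes from their proof, and convergence of Eq. (9) could also be extracted from it. They do not estimate the individual orders. Equation (3) does so with the correct dependence on $n$, as Sec. IX shows.

### B. Comparing with the theories of effective Hamiltonians

Burgarth et al. [3] bounded the time-uniform error of a block-diagonal evolution by $7\sqrt m\,v/d$, where $m$ is the number of levels. A KAM iteration removes the dependence on $m$ for pure point spectra [4]. For one band of width $w$, Ref. [14] proves convergence of the Schrieffer–Wolff series when $v<d/[16(1+2w/\pi d)]$.

For many bands, Szabó et al. [5] prove convergence of the Bloch series when $v<d/4\pi$. Their bound for the unitary transformation requires $v<(\sqrt2-1)d/2\pi$.

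Equation (15) holds for all $v<d/2$. The Bloch operator of the bands $I_\gamma$ is $TS^2$, so it converges in the same range. Reference [5] also allows interlacing components of the spectrum. Cutting such a spectrum at every gap of length at least $d$ produces our intervals, and $H_0+D$ is then block-diagonal for the original components as well.

## VI. AN ANGLE INEQUALITY

Term-by-term estimates do not give best constants at finite $v$. For these we need a nonperturbative tool. Write $\chi_\sigma(A)$ for the spectral projection of $A$ on a Borel set $\sigma$.

*Let $A$ and $B$ be self-adjoint on a common domain, and let $\sigma$ and $\tau$ be at distance at least $\delta>0$. If $\|B-A\|\le\delta$, then*

$$
\|\chi_\sigma(A)\,\chi_\tau(B)\|\le\sin\!\left(\frac\pi2\,\frac{\|B-A\|}{\delta}\right). \tag{17}
$$

The proof is given in Appendix A. The inequality of Bhatia, Davis and McIntosh [8,9] has the argument of this sine as its right-hand side. It carries no information once $\|B-A\|\ge2\delta/\pi$, whereas Eq. (17) stays below one for all $\|B-A\|<\delta$.

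The gain comes from using two facts together. The overlap of two evolving states contains no frequencies below $\delta$, and the *angle* between the states changes at a rate of at most $\|B-A\|$.

## VII. SHARP BOUND ON THE TRANSITION PROBABILITY

Let $\sigma$ and $\tau$ be any two sets of unperturbed energies at distance at least $\delta$. No gap in the spectrum is needed here. Take

$$
A=H_0,\qquad B=e^{iHt}H_0e^{-iHt}=H_0+H_1-e^{iHt}H_1e^{-iHt}.
$$

Then $\|B-A\|\le2v$ at every time, and $\chi_\tau(B)=e^{iHt}\chi_\tau(H_0)e^{-iHt}$. Equation (17) gives the following bound. *If $v\le\delta/2$, then*

$$
\sup_t\big\|\chi_\tau(H_0)\,e^{-iHt}\,\chi_\sigma(H_0)\big\|^2\le\sin^2\frac{\pi v}{\delta}. \tag{18}
$$

The left side is the largest probability of ever finding in $\tau$ a system prepared in $\sigma$. In particular, a complete transition is impossible for $v<\delta/2$.

For a spectral component isolated by the distance $d$, Ref. [5] bounds the amplitude by $(1-4\pi v/d)^{-1/2}-1$ when $v<d/4\pi$. Equation (18) replaces this by $\sin(\pi v/d)$, which is the best possible bound in that setting. If the component is a single interval, the smaller amplitude $2v/d$ is known [15,16]. Section IX shows that this smaller value fails for interlacing sets.

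## VIII. SHARP BOUND ON THE PERTURBED STATE

Let the spectrum of $H_0$ be the union of two sets $\sigma$ and $\tau$ at distance at least $d$, in any mutual position. Put $P=\chi_\sigma(H_0)$. Let $\widetilde P(\lambda)$ be the spectral projection of $H(\lambda)$ on the open $d/2$-neighbourhood of $\sigma$, and write $\widetilde P=\widetilde P(1)$.

The subspace perturbation problem [6,7,17] asks whether $\|\widetilde P-P\|<1$ for all $v<d/2$, and what the best bound is. Both questions have the following answer. *For every $v<d/2$,*

$$
\arcsin\|\widetilde P-P\|\le\frac{\pi v}{2d}<\frac\pi4 . \tag{19}
$$

To prove it we use the reflection that underlies the $\sin2\Theta$ theorems [15,18]. For $0\le\lambda\le1$, the unitary $K=2\widetilde P(\lambda)-1$ commutes with $H(\lambda)$. Hence

$$
KH_0K=H_0+\lambda(H_1-KH_1K).
$$

We apply Eq. (17) to $H_0$ and $KH_0K$, which differ by at most $2v$:

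$$
2\|(1-P)\widetilde P(\lambda)P\|=\|(1-P)KPK\|\le\sin(\pi v/d).
$$

Let $M(\lambda)=P\widetilde P(\lambda)P$ on the range of $P$. The square of the left side is $4\|M-M^2\|$. Every spectral value $m$ of $M(\lambda)$ therefore satisfies

$$
|2m-1|\ge\cos(\pi v/d)>0 .
$$

Next we use continuity in $\lambda$. For two orthogonal projections, $\|P-P'\|$ is the larger of $\|(1-P')P\|$ and $\|P'(1-P)\|$. The two parts of the spectrum of every $H(\lambda)$ lie in the closed $v$-neighbourhoods of $\sigma$ and $\tau$, which are at least $d-2v$ apart. Equation (17), applied to nearby values of $\lambda$, shows that $\widetilde P(\lambda)$ is norm-continuous.

The lowest spectral value of $M(\lambda)$ is thus continuous. It equals $1$ at $\lambda=0$ and cannot cross $1/2$. Consequently $M(1)\ge\cos^2(\pi v/2d)$, that is,

$$
\|(1-\widetilde P)P\|\le\sin(\pi v/2d).
$$

Exchanging $\sigma$ and $\tau$ gives the same bound for $\|\widetilde P(1-P)\|$. This proves Eq. (19).

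The bound of Ref. [7] reaches $\pi/2$ at $v=0.4548\ldots d$. By Eq. (19) the angle in fact stays below $\pi/4$ throughout $v<d/2$. Every state of the perturbed subspace keeps more than half of its weight in the unperturbed one.

## IX. EXAMPLES AND APPLICATION

### A. The two-state system

Take $H_0=(d/2)\sigma_z$ and $H_1=v\sigma_x$, with Pauli matrices $\sigma_x,\sigma_z$. Then

$$
P_+(\lambda)-P_-(\lambda)=\frac{\sigma_z+\lambda\varepsilon\sigma_x}{\sqrt{1+\lambda^2\varepsilon^2}},\qquad\widetilde E_\pm=\pm\frac d2\sqrt{1+\varepsilon^2}.
$$

At the time when $\widetilde E_+t=\pi/2$, the $n$th term of Eq. (9) is $-i(P_+^{(n)}-P_-^{(n)})$. With $k=\lfloor n/2\rfloor$ and $n\ge1$, its norm is

$$
4^{-k}\binom{2k}{k}\varepsilon^n\ge\frac{\varepsilon^n}{\sqrt{2n}} .
$$

The series therefore diverges for $v>d/2$, and the bound $3.5\,\varepsilon^n/\sqrt n$ is within a factor of five of the best possible one at every order. Since $W(\lambda)P_\pm W(\bar\lambda)^\dagger=P_\pm(\lambda)$, the radius of convergence in Sec. IV is optimal too.

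### B. A particle on a ring

On $2\pi$-periodic functions of $\theta\in[-\pi,\pi]$, take

$$
H_0=-id\,\frac{\partial}{\partial\theta},\qquad H_1=v\,\mathrm{sgn}\,\theta .
$$

The levels $E_k=kd$, $k\in\mathbb Z$, are nondegenerate, and $H_1$ has zero diagonal. With $F(\theta)=v|\theta|/d$ we have $H=e^{-iF}H_0e^{iF}$, so $\widetilde E_k=E_k$.

Let $\sigma$ consist of the even levels and $\tau$ of the odd ones. Then $J=2P-1$ is the translation by $\pi$. At $t=\pi/d$ we have $e^{-iH_0t}=J$ and

$$
e^{-iHt}=2\widetilde P-1=e^{-iF}Je^{iF}=e^{i\phi}J,\qquad\phi(\theta)=\frac vd\,(\pi-2|\theta|). \tag{20}
$$

Because $J\phi J=-\phi$, we get $(1-P)e^{-iHt}P=i\sin\phi\,P$. For $v\le d/2$ this operator has norm $\sin(\pi v/d)$, so Eq. (18) is an equality. Likewise,

$$
\|\widetilde P-P\|=\tfrac12\|e^{i\phi}-1\|=\sin(\pi v/2d),
$$

so Eq. (19) is an equality for every $v<d/2$.

Finally, the error of Wang's improved zeroth-order solution at this time is

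$$
\|e^{i\phi}-1\|=\frac{\pi}{2}\varepsilon+O(\varepsilon^3).
$$

The leading constant $\kappa_1=\pi/2$ in Eq. (10) therefore cannot be lowered.

## X. CONCLUSION AND DISCUSSION

The rearrangement proposed in Ref. [1] is exact, and it converges uniformly in time for all $v<d/2$. With shifted energies replaced by a block-diagonal Hamiltonian, the same is true for degenerate levels and continuous bands. Equations (11) and (16) give the error of any finite calculation from $v$ and $d$ alone. Equations (18) and (19) give the exact worst cases for the transition probability and for the rotation of spectral subspaces.

The results have limits. We have assumed that $H_1$ is bounded and independent of time. The numerical factors $3.5$, $10$ and $3$ are not optimal, and we do not claim that the factor $\sqrt n$ in Eq. (15) is. If $H_1$ only couples $\sigma$ to $\tau$, the gaps stay open for $v<\sqrt3\,d/2$ [19], and the best angle bound in that larger range is not determined here.

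## APPENDIX A: THE PROOF OF THE ANGLE INEQUALITY

We first prove a statement about functions of one variable.

*Let $f$ be a real $2\pi$-periodic trigonometric polynomial with $|f|\le1$, containing only frequencies $|k|\ge N\ge1$. If $\varphi=\arcsin f$ has Lipschitz constant $\Lambda$, then*

$$
\varphi(0)\le\frac{\pi\Lambda}{2N}. \tag{A1}
$$

With $f$ in place of $\arcsin f$ this is Bohr's inequality [20]. We use the classical method of comparing with the extremal function and counting sign changes, as in the Sturm–Hurwitz theorem. The new point is that monotonicity is applied to the angle, while orthogonality is applied to its sine.

Suppose that Eq. (A1) fails. Choose $\Lambda'>\Lambda$ such that

$$
a\equiv\pi\Lambda'/2N<\varphi(0)\le\pi/2 .
$$

Let $\psi$ be the triangular wave of period $2\pi/N$ with $\psi(t)=a-\Lambda'|t|$ for $|t|\le\pi/N$. It takes values in $[-a,a]$, and $\psi(t+\pi/N)=-\psi(t)$. Hence $\sin\psi$ contains only frequencies that are odd multiples of $N$. It follows that

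$$
w=f-\sin\psi=\sin\varphi-\sin\psi
$$

is orthogonal to every trigonometric polynomial of degree less than $N$.

Both $\varphi$ and $\psi$ lie in $[-\pi/2,\pi/2]$, so $w$ has the same sign as $\varphi-\psi$. Since $\Lambda'>\Lambda$, the function $\varphi-\psi$ is strictly monotone on each of the $2N$ intervals $[j\pi/N,(j+1)\pi/N]$ of the circle. On the two intervals adjacent to $0$ it increases away from $0$, where it is positive. It has no zero on these two intervals, and at most one on each of the others.

Thus $w$ has finitely many zeros and changes sign at $2m\le2N-2$ points $t_1,\dots,t_{2m}$. The trigonometric polynomial

$$
p(t)=\prod_{j=1}^{2m}\sin\frac{t-t_j}{2}
$$

has degree $m<N$ and changes sign at exactly these points. (If $m=0$, then $p=1$.) The product $wp$ has constant sign and vanishes only at finitely many points, so $\int_0^{2\pi}wp\,dt\ne0$. This contradicts the orthogonality and proves Eq. (A1).

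We now prove Eq. (17). Take unit vectors $x$ and $y$ in the ranges of $\chi_\sigma(A)$ and $\chi_\tau(B)$. By density we may suppose that both have bounded spectral support. We choose the phase so that $\langle x|y\rangle\ge0$.

Put $h=\delta/(N+1)$ and round the two operators down to multiples of $h$:

$$
A'=h\lfloor A/h\rfloor,\qquad B'=h\lfloor B/h\rfloor .
$$

Both $A-A'$ and $B-B'$ lie between $0$ and $h$, so $\|B'-A'\|\le\|B-A\|+h$. Define

$$
y(t)=e^{iA't/h}e^{-iB't/h}y,\qquad f(t)=\mathrm{Re}\,\langle x|y(t)\rangle .
$$

Rounded energies from $\sigma$ and from $\tau$ differ by at least $\delta-h=Nh$. Hence $f$ is a trigonometric polynomial containing only frequencies $|k|\ge N$.

The vector $y(t)$ moves on the unit sphere with speed

$$
\|\dot y(t)\|\le\|B'-A'\|/h\le\Lambda\equiv(\|B-A\|+h)/h .
$$

Regard the Hilbert space as a real one. Then $\arccos f(t)$ is the spherical distance from $x$ to $y(t)$, and by the triangle inequality it has Lipschitz constant $\Lambda$. So does $\arcsin f$. Equation (A1) gives

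$$
\arcsin\langle x|y\rangle\le\frac\pi2\,\frac{\|B-A\|+h}{\delta-h}.
$$

Letting $N\to\infty$ and taking the supremum over $x$ and $y$ proves Eq. (17).

## APPENDIX B: THE CALCULATIONS FOR A BAND

Here we prove Eq. (12) by the method of graph subspaces and Riccati equations, applied to complex $\lambda$.

We say that a bounded operator $Z$ has a bounded commutator with $H_0$ if $e^{iH_0t}Ze^{-iH_0t}$ is norm-Lipschitz in $t$. Equivalently, $Z$ preserves the domain of $H_0$ and $[H_0,Z]$ is bounded. This class is closed under products, adjoints and inverses [21]. It contains $\mathcal P$, because $[H_0,\mathcal P]=\lambda[\mathcal P,H_1]$. These facts justify the manipulations below when $H_0$ is unbounded.

Let $|\lambda|<\lambda_0\le1/\varepsilon$ be the largest disc on which $M$ is invertible. We have $\lambda_0>0$, since $M=P$ at $\lambda=0$. We first work in this disc.

**Algebraic identities.** The operator $\mathcal F=\mathcal PPM^{-1}P\mathcal P$ is idempotent and satisfies $\mathcal P\mathcal F=\mathcal F\mathcal P=\mathcal F$. Hence $\mathcal P-\mathcal F$ is an idempotent, continuous in $\lambda$ and zero at $\lambda=0$. A nonzero idempotent has norm at least one, so $\mathcal P=\mathcal F$ throughout the disc.

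Since $\mathcal PP=(P+X)M$ and $P\mathcal P=M(P+Y)$, this is the first identity in Eq. (12). The second follows from

$$
M=(P\mathcal P)(\mathcal PP)=M(P+YX)M .
$$

**The Riccati equation.** We have $(Q-X)(P+X)=0$, and therefore $(Q-X)\mathcal P=0$. Since $P+X=\mathcal PPM^{-1}$ and $\mathcal P$ commutes with $H(\lambda)$, it follows that $(Q-X)H(\lambda)(P+X)=0$. In other words,

$$
C\equiv[H_0,X]=-\lambda(Q-X)H_1(P+X),\qquad\|C\|\le|\lambda|v\,(1+\|X\|^2). \tag{B1}
$$

**The norm of $X$.** We claim that $d\|X\|\le\|C\|$. This is the estimate of Davis and Kahan [15], and its proof is short.

Take a bounded subinterval of $I_\gamma$ with spectral projection $P'$. Shift the energy so that this subinterval is $[-b,b]$. On the range of $Q$, the inverse of $H_0$ has norm at most $1/(b+d)$. From $H_0XP'=CP'+XP'H_0$ we obtain

$$
(b+d)\|XP'\|\le\|C\|+b\|XP'\| .
$$

Letting the subinterval increase to $I_\gamma$ proves the claim.

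With Eq. (B1) this gives

$$
2\|X\|\le\rho\,(1+\|X\|^2).
$$

As $\rho<1$, the value $\|X\|=1$ is excluded. Since $X$ is continuous and vanishes at $\lambda=0$, we have $\|X\|<1$, and hence $\|X\|\le r$. Equation (B1) then gives $\|C\|\le|\lambda|v(1+r^2)=rd$. The same bounds hold for $Y(\lambda)=X(\bar\lambda)^\dagger$.

**The size of the disc.** We now have $\|M^{-1}\|\le1+r^2\le2$ for $|\lambda|<\lambda_0$. If $\lambda_0<1/\varepsilon$, this uniform bound makes $M$ invertible on the circle $|\lambda|=\lambda_0$, and so on a larger disc. That contradicts the choice of $\lambda_0$. Hence $\lambda_0=1/\varepsilon$, and Eq. (12) is proved.
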